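# Nested Artin approximation for D-finite series and the Stokes phenomenon

Claude

*Autonomous unpublished manuscript*

*Abstract*: Nested Artin approximation is shown to hold for all analytic equations built from a given family of D-finite power series if and only if the differential equations of these series have no Stokes phenomenon. This extends Popescu's theorem from algebraic series to elementary, elliptic, modular and $G$-functions, and it locates the source of the divergence in Gabrielov's counterexample.

## Introduction

In 1968, Artin proved that formal solutions of analytic equations can be approximated by convergent ones [Ar1]. He then asked whether this remains true when the unknowns are required to depend on nested sets of variables [Ar2]. Gabrielov's counterexample [Gb1] to a question of Grothendieck [Gr] shows that it does not, even for linear equations.

Three kinds of positive results are classical. Gabrielov answered Grothendieck's question affirmatively under a rank condition [Gb2, BCR]. Denef and Lipshitz treated constrained unknowns depending on a single variable [DL]. Popescu proved nested approximation for all *algebraic* equations [Po]; see [CPR] for the linear case and its equivalence with Grothendieck's question.

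Alonso, Castro-Jiménez, Hauser and Koutschan [ACHK] traced Gabrielov's example to a growth of coefficients in an infinite standard basis, fed by the fast decay of the coefficients of $\exp z$. They pointed to Eisenstein's theorem on denominators as a possible reason why algebraic series behave better.

All series in Gabrielov's linear example are D-finite: they satisfy a holonomic system of linear differential equations with polynomial coefficients. In this paper we determine exactly which D-finite series, in any number of variables, can produce a counterexample. They are those whose differential equations exhibit a *Stokes phenomenon*, possibly far from the origin. For all others, nested approximation holds for nonlinear equations and any number of nests. Thus $\exp z$ is harmless, and so is every convergent univariate D-finite series with denominators as in Eisenstein's theorem. The Bessel, Airy and error functions each give counterexamples.

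The positive part follows the strategy of Kurke and Popescu, as presented in [DL, CPR]. One adjoins all formal series in the inner variables and applies Popescu's theorem to the resulting ring. For algebraic series this ring is known to be Noetherian. For transcendental series, proving this is the main difficulty. We use Wilkie's description of definable holomorphic functions [Wi], an argument with Maurer–Cartan forms in the spirit of Ax–Schanuel theorems [Ax, BCFN], and a gluing argument on a resolution of singularities.

The negative part encodes the parallel transport of a differential equation in a nested linear system. The link between parallel transport and divergent formal solutions appears, for another purpose, in [GLP].

## The Stokes condition

Let $F(x,y)$ be a vector of convergent complex power series in $x=(x_1,\dots,x_n)$ and $y=(y_1,\dots,y_m)$. Assign to each $y_j$ a *scope* $s_j\le n$. A solution $y(x)$ of $F(x,y(x))=0$ with $y(0)=0$ is *nested* if each $y_j$ depends only on $x_1,\dots,x_{s_j}$. For linear equations we allow constant terms, which a translation removes. We say that *nested approximation holds* for $F$ if, for all scopes, every formal nested solution agrees up to any prescribed degree with a convergent nested solution.

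A *connection* is an integrable system $dY=\Omega Y$, where $\Omega$ is an $r\times r$ matrix of regular $1$-forms on a smooth affine variety $B$. Pull it back to an algebraic curve mapping to $B$. At each point of the smooth completion of the curve there is, in a ramified parameter $\zeta$, a formal fundamental matrix
$$\widehat H(\zeta)\exp\big(Q(\zeta)+L\log\zeta\big).$$
Here $\widehat H\in GL_r(\mathbb C((\zeta)))$, the matrix $Q$ is diagonal with entries in $\zeta^{-1}\mathbb C[\zeta^{-1}]$, and $L$ is constant and commutes with $Q$.

The connection is *Stokes-free* if $\widehat H$ converges for all curves and all points. Equivalently, all Stokes matrices are trivial [vPS]. Every formal Laurent series solution along a curve then converges. Regular singular connections and connections of rank one are Stokes-free. The property is preserved by pull-backs, sums, tensor products, duals, subquotients and direct images under finite étale maps.

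A holomorphic germ $g$ at a point of a smooth variety is *D-finite* if its derivatives span a finite dimensional space over the rational functions. A basis $G$ of this space satisfies a connection $dG=\Omega G$. We call $g$ *Stokes-free* if this connection is Stokes-free on some dense Zariski open set. It suffices that $g$ be a rational linear combination of the entries of a solution of some Stokes-free connection.

For a set $\mathcal G$ of convergent series, let $\langle\mathcal G\rangle$ be the smallest family of subalgebras of the rings $\mathbb C\{x_1,\dots,x_n\}$, $n\ge0$, which contains the coordinates and $\mathcal G$, and is closed under partial derivatives, composition and implicit functions. It contains all algebraic series.

**Theorem 1.** (Stokes criterion) *Let $\mathcal G$ be a set of convergent D-finite series, in any numbers of variables. The following are equivalent.*

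*(i) Every series in $\mathcal G$ is Stokes-free.*

*(ii) Nested approximation holds for all $F$ with entries in $\langle\mathcal G\rangle$.*

*(iii) Nested approximation holds for all homogeneous linear systems with coefficients in $\langle\mathcal G\rangle$.*

*Remarks.* (a) Condition (i) holds for $\exp z$, $\log(1+z)$, polylogarithms, the series ${}_{p+1}F_p$, and periods of families of algebraic varieties. Through inverse functions, (ii) also covers elliptic functions and the $q$-expansions of modular functions.

(b) Let $g\in\mathbb Q[[z]]$ be convergent and D-finite, with $g(mz)-g(0)\in\mathbb Z[[z]]$ for some $m\ge1$. Then $g$ is a $G$-function. By the theorems of Chudnovsky and Katz, the minimal equation of any $G$-function is regular singular [An], so (i) holds. For D-finite series, this confirms the suggestion of [ACHK] about Eisenstein's theorem.

(c) Condition (i) fails for $J_0$, $\mathrm{Ai}$ and $\mathrm{erf}$. It also fails for $\int_0^z \exp(t)(1-t)^{-1}dt$, whose coefficients decay only like $1/k$.

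(d) Apply (iii) to $r(y)=\sum a_i(x,y)(y_i-f_i(x))$. Under (i), the formal relations between series $f_i\in\langle\mathcal G\rangle$ are therefore generated by convergent ones, and Grothendieck's question has a positive answer.

The implication (ii) ⇒ (iii) is clear. The next two sections prove (i) ⇒ (ii), and the section after them proves (iii) ⇒ (i).

## Definable series

Expand the real field by the real and imaginary parts of all Stokes-free functions, restricted to compact polydiscs in their domains. The word *definable* refers to this structure, with parameters. It is a reduct of $\mathbb R_{\rm an}$, hence o-minimal. Let $\mathcal W_n$ be the ring of definable holomorphic germs at $0\in\mathbb C^n$.

The family $\mathcal W$ is closed under derivatives, composition and implicit functions. Under (i) it therefore contains $\langle\mathcal G\rangle$, and (ii) follows from a more precise statement.

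**Theorem 2.** (Nested approximation in $\mathcal W$) *Let $F$ have entries in $\mathcal W$. Every formal nested solution of $F=0$ agrees up to any prescribed degree with a nested solution in $\mathcal W$.*

Weierstrass division holds in $\mathcal W$, because the remainder is obtained by interpolation at the roots of the divisor [PS]. So $\mathcal W_n$ is a regular Henselian local ring with completion $\mathbb C[[x]]$. Being stable under partial derivatives, it is excellent [Ma, Thm. 102].

A *$\mathcal W$-algebra* is a quotient of some $\mathcal W_n$. A $\mathcal W$-domain $Z$ is excellent and Henselian, so it defines a reduced irreducible analytic germ. It is finite over the ring of definable germs in suitable linear coordinates $s=(s_1,\dots,s_{\dim Z})$. A derivation from $Z$ to a field containing $Z$ is *analytic* if it obeys the chain rule for all functions in $\mathcal W$. The analytic derivations are the linear combinations of the $\partial/\partial s_i$.

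**Lemma 1.** (Local form) *Let $(B,\Omega)$ be Stokes-free. There is a smooth projective variety $\overline B'$, dominating any given projective compactification of $B$, with a simple normal crossings divisor whose complement $B'$ is finite and surjective over $B$, such that the following holds. At each point of $\overline B'$, take algebraic local coordinates $\zeta$ in which the divisor is $\zeta_1\cdots\zeta_l=0$. Then there is a fundamental matrix*
$$H\exp\Big(Q+\sum_{i\le l}L_i\log\zeta_i\Big),\tag{1}$$
*where $Q$ is diagonal, the $L_i$ are constant, all of $Q,L_1,\dots,L_l$ commute, and $H^{\pm1}$ and $Q$ have entries in $\mathcal W_n[1/(\zeta_1\cdots\zeta_l)]$.*

*Proof.* By the theorem of Kedlaya and Mochizuki [Ke, Mo], after blowing up the boundary, (1) holds at every point with formal meromorphic $H$ and $Q$, once roots of the boundary coordinates are adjoined. Kawamata's covering lemma [Ka, Thm. 17] provides these roots globally.

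The polar part of $Q$ along $\zeta_i=0$ consists of the exponential parts of the one-variable formal decomposition over the function field of this divisor. Its coefficients are thus algebraic. Absorbing into $H$ the monomials of $Q$ without pole, we may take $Q$ algebraic.

The connection with matrix $dQ+\sum L_i\,d\zeta_i/\zeta_i$ is now algebraic on an étale neighbourhood. It is Stokes-free, being a sum of products of rank one and regular singular connections. So $H^{\pm1}$ are formal solutions of Stokes-free connections, and they converge on every line through $\zeta=0$ not contained in the divisor. By Hartogs' theorem, they converge. After clearing denominators, their entries are Stokes-free germs and hence lie in $\mathcal W_n$. ∎

**Lemma 2.** (Restriction) *The restriction of a Stokes-free germ $h$ to a smooth algebraic subvariety $W$ is Stokes-free.*

*Proof.* Cutting by one local coordinate at a time, we may assume that $W$ is a hypersurface. Let $G$ be a basis of the derivatives of $h\neq0$, with first entry $h$. Apply Lemma 1 to its connection, with $W$ in the boundary. Let $D$ be a boundary component of $\overline B'$ over $W$, with function field $K$, and take algebraic coordinates in which $D$ is $t=0$.

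The solutions of $\partial_tY=\Omega(\partial_t)Y$ in $K((t))^r$ form a finite dimensional $K$-space $N$. The remaining derivations induce a connection on $N$. It is independent of the coordinates, since $N=\Lambda/t\Lambda$ for the largest finitely generated $K[[t]]$-module $\Lambda\subset K((t))^r$ on which the original connection has no pole.

For a field $K'\supset K$, the solutions in $K'((t))^r$ form $N\otimes_KK'$, as one sees by applying $K$-linear forms to their coefficients. Take for $K'$ a field of meromorphic germs on $D$. Then $G$ is a horizontal element of $N\otimes K'$. So $h|_D$ is a $K$-linear combination of the entries of a solution of $N$.

It remains to see that $N$ is Stokes-free. At any point of $D$, use (1) with $t=\zeta_1$. The space $N\otimes K'$ is spanned by the vectors
$$H\exp(q-q|_D)\,\zeta_1^m\,c,$$
where $c$ is constant, $L_1c=mc$ with $m\in\mathbb Z$, and $Qc=qc$ with $q$ having no pole along $D$. On these vectors the connection has matrix $dq|_D+\sum_{i\ge2}L_i\,d\zeta_i/\zeta_i$. Thus a convergent meromorphic base change transforms $N$ into a sum of products of rank one and regular singular connections. The base change is holomorphic and invertible wherever both connections are nonsingular, so it can be restricted to curves. ∎

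A *frame* of $(B,\Omega)$ over a ring $K$ is a $K$-valued point $v=(b,Y)$ of $B\times GL_r$. It has the $\mathfrak{gl}_r$-valued form
$$\omega=Y^{-1}(dY-b^*\Omega\,Y).$$
If $Y_0$ is a local fundamental matrix and $c=Y_0^{-1}Y$, then $\omega=c^{-1}dc$. So for derivations $D,D'$ of $K$ we have the Maurer–Cartan equation
$$D\omega(D')-D'\omega(D)-\omega([D,D'])+[\omega(D),\omega(D')]=0.\tag{2}$$

**Lemma 3.** (Algebraic model) *Let $Z$ be a $\mathcal W$-domain with coordinates $z_1,\dots,z_N$, and let $s$ be as above. Let $\mathcal A_0\subset\operatorname{Frac}Z$ be the $\mathbb C$-algebra generated by all $\partial^\alpha z_j/\partial s^\alpha$. Then $\mathcal A_0$ embeds as a differential ring into a finitely generated $\mathbb C$-domain $\mathcal A$ which carries a frame of a Stokes-free connection, such that:*

*(a) $\omega(\partial/\partial s_i)=0$ for all $i$;*

*(b) for each $a\in\mathcal A$, the Kähler form $da-\sum(\partial a/\partial s_i)\,ds_i$ is an $\mathcal A$-linear combination of the entries of $\omega$.*

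*Proof.* On a sheet of a small irreducible representative, the $z_j$ are definable holomorphic functions of $s$. We use Wilkie's theorem [Wi, Thm. 1.10], see also [JKLS]. It concerns a family of holomorphic functions closed under derivatives and Schwarz reflection, as the Stokes-free functions are. It states that near a generic point, every holomorphic function definable from restrictions of the family is obtained from the family and polynomials by composition and implicit functions.

Hence, on some open set, the $z_j$ are among holomorphic functions $a_1(s),\dots,a_M(s)$ which satisfy $M$ equations with nonzero Jacobian determinant with respect to $a$. These equations are polynomial in $s$, $a$ and finitely many Stokes-free functions $h_j(s,a)$.

Let $W$ be the Zariski closure of the graph of $a$. Move the base point so that it is smooth on $W$. By Lemma 2, the $h_j|_W$ are entries of solutions of one Stokes-free connection on an open set $B\subset W$. After moving the base point again, $b=(s,a)$ lies in $B$. Let $Y$ be a fundamental matrix evaluated along $b$, and put $\mathcal K=\mathbb C(s,a,Y)$. Then (a) holds.

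Let $D$ be a derivation of $\mathcal K$ with $Ds=0$ and $\omega(D)=0$. The vector $Db$ is tangent to $W$, and $D(h_j(b))=dh_j(Db)$. Applying $D$ to the $M$ equations gives $Da=0$, and then $DY=0$. So the $ds_i$ and the entries of $\omega$ span the differentials of $\mathcal K$.

By (a), the coefficient of $ds_i$ in such an expression for the differential of an element is its derivative with respect to $s_i$. Therefore $\mathcal K$ is a differential field and satisfies (b). Take for $\mathcal A$ the ring $\mathbb C[s,a,Y]$ with a suitable element inverted. ∎

## Adjoining formal series

Let $A$ be a *complete algebra*, i.e., a quotient of a formal power series ring over $\mathbb C$. For a finite subset $\lambda$ of its maximal ideal $\mathfrak m$, put
$$A_\lambda=\{h(\lambda):h\in\mathcal W\}\subset A,\qquad A_\lambda\langle t\rangle=\{h(\lambda,t):h\in\mathcal W\}\subset A[[t]],$$
where $t=(t_1,\dots,t_n)$. Then $A$ is the directed union of the $\mathcal W$-algebras $A_\lambda$. Let $A\langle t\rangle$ be the union of the $A_\lambda\langle t\rangle$. It is a local ring.

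If $A_\lambda=\mathcal W_m/J$, then $A_\lambda\langle t\rangle=\mathcal W_{m+n}/J\mathcal W_{m+n}$, by expansion in $t$ and Krull's intersection theorem. It follows that $A\langle t\rangle$ is flat over $A$, and that $A\langle t\rangle/\mathfrak aA\langle t\rangle=(A/\mathfrak a)\langle t\rangle$ for every ideal $\mathfrak a$ of $A$.

**Theorem 3.** (Noetherianity) *For every complete algebra $A$, the ring $A\langle t\rangle$ is Noetherian with completion $A[[t]]$.*

*Remarks.* (a) With all convergent series in place of $\mathcal W$ the statement is false. Otherwise the proof of Theorem 2 below would contradict Gabrielov's example.

(b) The proof is by induction on $\dim A$. The next lemma is part of this induction.

Suppose that $A$ is a domain. Write $E$ and $E_\lambda$ for the fraction fields of $A$ and $A_\lambda$, and $U_\lambda$ for the analytic germ of $A_\lambda$. A Noether normalization $\mathbb C[[x_1,\dots,x_d]]\subset A$ gives *formal derivations* $\partial_1,\dots,\partial_d$ of $E$. Their restrictions to $E_\lambda$ are analytic. However, $\dim U_\lambda$ may be much larger than $d$, so they give only a few of the directions in $U_\lambda$.

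**Lemma 4.** (From formal to analytic directions) *Let $A$ be a complete domain, and assume Theorem 3 in dimensions less than $\dim A$. Let $v$ be a frame of a Stokes-free connection over the algebraic closure $\overline E$, and let $\mathfrak h\subset\mathfrak{gl}_r(\mathbb C)$ be a Lie subalgebra. Suppose that $\omega(\partial_i)\in\mathfrak h\otimes\overline E$ for all $i$. Then for large $\lambda$, the frame is algebraic over $E_\lambda$, and $\omega(D)\in\mathfrak h\otimes\overline E$ for all analytic derivations $D$ of $E_\lambda$.*

*Proof.* We may assume $\dim A\ge1$. We may also replace $A$ by a finite extension domain $A[\theta]$. Indeed, the rings $A_\lambda[\theta]$ are cofinal among its $\mathcal W$-subalgebras and have the same analytic derivations as $A_\lambda$. So assume that $v=(b,Y)$ is defined over $E$, and that $b$ is a point of the variety $B'$ of Lemma 1.

Let $\Gamma\subset GL_r$ be the smallest algebraic group whose Lie algebra $\mathfrak g$ contains $\mathfrak h$. By Chevalley's theorems [Bo, 5.1 and 7.9], $[\mathfrak g,\mathfrak g]\subset\mathfrak h$, and $\Gamma$ is the stabilizer of a line $\mathbb C\ell$ in a representation $\rho$ of $GL_r$. Put $y=\rho(Y)\ell$, with coordinates ordered so that $y_1\ne0$. Choose $0\neq\delta\in\mathfrak m$ such that $v$ is a frame over $A[1/\delta]$ and $y_1$ is a unit there.

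*Step 1: Resolution.* By [Hi], there is a blowup $X\to\operatorname{Spec}A$ of an ideal $(a_0,\dots,a_N)$ such that $X$ is regular, $\mathfrak m\mathcal O_X$ is invertible, the divisor $\delta=0$ has simple normal crossings, and $b$ extends to a map $X\to\overline B'$. Let $X_0\subset\mathbb P^N(\mathbb C)$ be the special fibre.

For large $\lambda$, let $X'_\lambda$ be the blowup of the same elements in $\operatorname{Spec}A_\lambda$, and let $X_\lambda$ be its normalization. We also regard these as analytic spaces, proper over $U_\lambda$. The scheme $X$ is the projective limit of the $X'_\lambda$, so for large $\lambda$ the special fibre of $X'_\lambda$ is $X_0$. Since $X$ is normal, it maps to $X_\lambda$, and this embeds $X_0$ into $X_\lambda$. The map $X\to X_\lambda$ factors through $X'_\mu$ for large $\mu$. Therefore *the whole special fibre of $X_\mu$ maps into $X_0\subset X_\lambda$ for large $\mu$*.

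For $p\in X_0$, let $\mathcal O_{\lambda,p}$ be the $\mathcal W$-algebra of the germ $(X_\lambda,p)$. It is a normal domain. Let $\mathcal O_p$ be the direct limit of these rings, and $\widehat{\mathcal O}_p$ the completed local ring of $X$. If $A[t]/I$ is a chart of $X$ centered at $p$, then $\mathcal O_p=A\langle t\rangle/(I)$ and $\widehat{\mathcal O}_p=A[[t]]/(I)$.

We do not yet know that $\mathcal O_p\to\widehat{\mathcal O}_p$ is injective. But $\mathcal O_p/(\delta^k)$ is Noetherian by hypothesis, so it embeds into its completion. This gives:

$(*)$ *An element of $\mathcal O_p[1/\delta]$ whose image lies in $\widehat{\mathcal O}_p$ belongs to $\mathcal O_p$.*

Let $\xi_1,\dots,\xi_l$ be local equations on $X$ of the components of $\delta=0$ through $p$. The units of $\widehat{\mathcal O}_p[1/\delta]$ are monomials in $\xi^{\pm1}$ times units of $\widehat{\mathcal O}_p$. So by $(*)$, an element of $\mathcal O_p[1/\delta]$ with invertible image is invertible.

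Finally, pull back (1) by $b$ and absorb the powers of units into $H$. For large $\lambda$ we get, near $p$ on $X_\lambda$, a fundamental matrix
$$Y_0=H\exp\Big(Q+\sum L_i\log\xi_i\Big)\tag{3}$$
of the same shape, with $H^{\pm1}$ and $Q$ over $\mathcal O_{\lambda,p}[1/\delta]$.

*Step 2: Gluing.* Consider a system $dw=\Theta(w)$, where $\Theta$ is polynomial in the vector $w$ with coefficients which are $1$-forms over $A_\lambda[1/\delta]$. Let $\widehat w$ be a vector over $A[1/\delta]$. Suppose that for each $p\in X_0$ there is a solution $w_p$ over some $\mathcal O_{\mu,p}[1/\delta]$ whose image in $\widehat{\mathcal O}_p[1/\delta]$ is $\widehat w$. *We claim that $\widehat w$ is a solution on $U_\mu$ for large $\mu$.*

For some $k$, the vector $\delta^k(w_p-\widehat w)$ is holomorphic on a neighbourhood $V_p$ of $p$. Shrink $V_p$ so that all irreducible components of $V_p\cap X_0$ contain $p$. The subschemes of $X$ defined by the $\mathfrak m^j$ are Cartier divisors, so they have no embedded components. The restriction of our vector to each of them vanishes near $p$, hence over all of $V_p\cap X_0$. So $w_p$ has image $\widehat w$ at every point of $V_p\cap X_0$.

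Cover $X_0$ by finitely many $V_p$ and pull them back to a common $X_\lambda$. Let $p''\in X_0\cap V_p\cap V_{p'}$. At $p''$, the ideal of the entries of $\delta^k(w_p-w_{p'})$ maps to zero in $\widehat{\mathcal O}_{p''}$, so it contains no power of $\delta$. By the Nullstellensatz, $w_p=w_{p'}$ at some points with $\delta\ne0$ arbitrarily close to $p''$. Both vectors solve the same differential equation along every path, and by normality the set $\delta\neq0$ is connected near $p''$. Thus $w_p=w_{p'}$ near $p''$.

The $w_p$ therefore glue to a solution $w$ on a neighbourhood of $X_0$ in $X_\lambda$. By Step 1 and properness, for large $\mu$ the pull-back of $w$ to $X_\mu$ is defined over a full neighbourhood of the origin of $U_\mu$. It is definable there, by compactness of the special fibre.

Let $\varphi$ be an entry of $\delta^k(w-\widehat w)$. Take its characteristic polynomial with respect to a finite projection of $U_\mu$ onto a polydisc. The coefficients are bounded, hence holomorphic, and they are definable. So they lie in $A_\mu$. Since $\varphi$ maps to $0$ in $\widehat{\mathcal O}_p$, so does the constant term. As $A_\mu\subset A\subset\widehat{\mathcal O}_p$, the constant term is zero. Since $U_\mu$ is irreducible, $\varphi=0$. This proves the claim.

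*Step 3: The form $\omega$ is $\mathfrak g$-valued on $U_\mu$ for large $\mu$.* We have
$$dy-\rho(\Omega)y=\rho(Y)\rho(\omega)\ell.$$
So $\omega$ is $\mathfrak g$-valued exactly when $y$ spans a horizontal line. This means that $\widehat w=y/y_1$ solves
$$dw=\rho(\Omega)w-(\rho(\Omega)w)_1\,w.$$
By hypothesis it does so over $\widehat{\mathcal O}_p$. We construct the local solutions required in Step 2.

The matrix $\rho(Y_0)$ again has the shape (3), say with data $H',Q',L'_i$. Split the space into blocks $\kappa$ on which $Q'=q_\kappa$ is scalar and $L'_i=\nu_{\kappa i}+N_i$, with $\nu_{\kappa i}\in\mathbb C$ and $N_i$ strictly upper triangular. Put $\theta_\kappa=dq_\kappa+\sum\nu_{\kappa i}\,d\xi_i/\xi_i$.

Suppose that $\theta_\kappa-\theta_{\kappa'}$ is a logarithmic derivative in $\operatorname{Frac}\widehat{\mathcal O}_p$. Comparing pole orders and residues, we find that $q_\kappa-q_{\kappa'}$ has no pole and that all $\nu_{\kappa i}-\nu_{\kappa'i}$ are integers. By $(*)$, the function $\exp(q_\kappa-q_{\kappa'})\,\xi^{\nu_\kappa-\nu_{\kappa'}}$ is a unit of $\mathcal O_p[1/\delta]$. We absorb it into $H'$ and merge the two blocks. So we may assume that no such pair of blocks exists.

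Consider $y'=H'^{-1}y$ over $\operatorname{Frac}\widehat{\mathcal O}_p$. In each block where $y'\ne0$, its last nonzero coordinate has logarithmic derivative $\theta_\kappa+\alpha$, with a form $\alpha$ independent of $\kappa$. Hence only one block occurs. After division by that coordinate,
$$dy'=\sum N_iy'\,d\xi_i/\xi_i.$$
Exact forms have no residues, so descending induction on the coordinates shows that $y'$ is now a constant vector $\ell'$, killed by all $N_i$.

The vector $H'\ell'$ thus spans a horizontal line on $X_\lambda$ near $p$. Its image is a unit multiple of $y$, because the entries of either vector generate the unit ideal of $\widehat{\mathcal O}_p[1/\delta]$. So its first coordinate is invertible in $\mathcal O_p[1/\delta]$. Dividing by this coordinate gives $w_p$, and Step 2 applies.

*Step 4: The form $\omega$ is $\mathfrak h$-valued on $U_\mu$ for large $\mu$.* Let $\chi$ be a linear form on $\mathfrak g$ vanishing on $\mathfrak h$, and put $\eta=\chi(\omega)$. The image of $\eta$ over $\widehat{\mathcal O}_p$ is zero. We shall apply Step 2 to $dw=\eta$ with $\widehat w=0$.

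Since $\chi$ kills $[\mathfrak g,\mathfrak g]$, it is a linear combination of the differentials of algebraic homomorphisms from $\Gamma$ to $\mathbb G_a$ and $\mathbb G_m$. By Step 3, the matrix $c=Y_0^{-1}Y$ takes values in $\Gamma$, up to a constant left factor. So $\eta$ has a primitive which is a linear combination of regular functions of $c$ and their logarithms. By (3), this primitive is elementary over a differential subfield of $\operatorname{Frac}\mathcal O_{\lambda,p}$.

Liouville's theorem for several derivations [Ro, Thm. 3] says that a form with an elementary primitive can be written as
$$\eta=du+\sum\gamma_j\,du_j/u_j,$$
with $u,u_j$ in the base field and $\gamma_j\in\mathbb C$. We may take the $\gamma_j$ linearly independent over $\mathbb Q$.

The form $\eta$ has poles only on $\delta=0$. Comparing pole orders and residues along the other prime divisors, and using normality, we get $u,u_j^{\pm1}\in\mathcal O_{\lambda,p}[1/\delta]$. The same comparison over $\widehat{\mathcal O}_p$, where $\eta=0$, shows that the images of $u$ and $u_j^{\pm1}$ have no poles. By $(*)$, these elements lie in $\mathcal O_p$.

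Hence $w_p=u+\sum\gamma_j\log u_j$ lies in $\mathcal O_p$. Subtract its value at $p$. Its image then has zero differential and zero constant term, so it is $0$. Step 2 gives $\eta=0$ on $U_\mu$. Finitely many forms $\chi$ cut out $\mathfrak h$, so the lemma is proven. ∎

We also need a flatness criterion which does not assume that the base ring is Noetherian.

**Lemma 5.** (Flatness) *Let $R\to S$ be a ring homomorphism with $S$ Noetherian. Suppose that for each prime $\mathfrak P$ of $S$, with preimage $\mathfrak p$ and residue field $\kappa(\mathfrak p)$, the ideal $\mathfrak pR_{\mathfrak p}$ is finitely generated and $\operatorname{Tor}_i^R(\kappa(\mathfrak p),S_{\mathfrak P})=0$ for $i>0$. Then $S$ is flat over $R$.*

*Proof.* By localization and induction on the height of $\mathfrak P$, we may assume that $R$ and $S$ are local and that $S$ is flat at its nonmaximal primes. Then for $i>0$ and any $R$-module $M$, each element of $T_i(M)=\operatorname{Tor}_i^R(M,S)$ is killed by a power of $\mathfrak P$.

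Let $\mathfrak p=(a_1,\dots,a_l)$. We show by descending induction on $j$ that $T_i(M)=0$ for $i>0$ whenever each element of $M$ is killed by a power of $(a_1,\dots,a_j)$. For $j=l$, the module is a union of modules of finite length, and the hypothesis applies. For $j<l$, put $a=a_{j+1}$. The induction hypothesis applies to the kernel and cokernel of $M\to M[1/a]$, and $T_i(M[1/a])=T_i(M)[1/a]=0$. So $T_i(M)=0$. The case $j=0$ is the assertion. ∎

*Proof of Theorem 3.* Put $R=A\langle t\rangle$, $R_\lambda=A_\lambda\langle t\rangle$ and $S=A[[t]]$. The rings $R$ and $S$ have the same quotients by the powers of their maximal ideals. So it suffices to show that $S$ is flat over $R$, since Noetherianity descends under faithfully flat maps.

We verify the conditions of Lemma 5. As $R$ and $S$ are flat over $A$, we may divide by $\mathfrak P\cap A$. Thus let $A$ be a domain with $\mathfrak P\cap A=0$. We shall prove that *$\mathfrak pR_{\mathfrak p}$ is generated by a sequence which is regular in both $R_{\mathfrak p}$ and $S_{\mathfrak P}$*. The Koszul complex then gives the vanishing of Tor.

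*Step 1: The sequence.* Write $\mathfrak p_\lambda=\mathfrak p\cap R_\lambda$. The rings $S_{\mathfrak P}$ and $(R_\lambda)_{\mathfrak p_\lambda}$ are localizations of étale algebras over $\mathbb C[[x,t]]$ and over some $\mathcal W_m$, respectively. They are therefore regular, and the Jacobian criterion holds in them.

The derivations $\partial_i$ and $\partial/\partial t_j$ act on $S_{\mathfrak P}$, and they preserve $R_{\mathfrak p}$ by the chain rule. Choose $f=(f_1,\dots,f_h)$ in $\mathfrak p$ whose gradients modulo $\mathfrak P$ form a basis of the span of the gradients of all elements of $\mathfrak p$. Then $f$ is part of a regular system of parameters of $S_{\mathfrak P}$, and of $(R_\lambda)_{\mathfrak p_\lambda}$ for large $\lambda$. So it is a regular sequence in $S_{\mathfrak P}$ and in $R_{\mathfrak p}$.

Consider the $R_{\mathfrak p}$-linear combinations of our derivations which kill $f$. By the choice of $f$, they preserve $\mathfrak pR_{\mathfrak p}$. They span the tangent space of the regular local ring $S_{\mathfrak P}/(f)$, so a proper ideal of this ring which is stable under them is zero. Hence $\mathfrak p\subset(f)S_{\mathfrak P}$.

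It remains to prove $\mathfrak pR_{\mathfrak p}=(f)$. For this we may replace $\mathfrak P$ by the smaller prime defined by $f$, which has the same preimage in $R$. So assume $\mathfrak PS_{\mathfrak P}=(f)$.

Let $E'\supset E$ be the residue field of $\mathfrak P$. Let $\mathfrak D$ be the space of $E'$-linear combinations of the $\partial_i$ and $\partial/\partial t_j$ which kill $f$ modulo $\mathfrak P$. It is the span of the formal derivations of $E'$, and its field of constants is $\mathbb C$. Fix $g\in\mathfrak p$, and fix $\lambda$ with $f,g\in R_\lambda$.

*Step 2: A Lie algebra.* Apply Lemma 3 to $Z=R_\lambda/\mathfrak p_\lambda\subset E'$, with coordinates $z=(\lambda,t)$. Each $D\in\mathfrak D$ equals $\sum D(s_i)\,\partial/\partial s_i$ on $\mathcal A_0$. This formula extends $D$ to the nonzero finitely generated $E'$-algebra $E'\otimes_{\mathcal A_0}\mathcal A$.

Divide this algebra by a maximal proper $\mathfrak D$-stable ideal. The quotient is a domain whose fraction field $k$ has constants $\mathbb C$; see [vPS, Lemma 1.17], whose proof applies to any family of derivations. We obtain a frame $v$ over $k$ with $\omega(\mathfrak D)=0$.

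Let $K\subset k$ be generated over $E$ by the image of $\mathcal A$, and choose in this image a transcendence basis $w$ of $K$ over $E$. Extend the $\partial_i$ to $K$ by $\partial_iw=0$. Let $\mathfrak T$ be the $K$-span of the $\partial_i$ and the $\partial/\partial w_j$.

By (2), each $D\in\mathfrak T$ with $\omega(D)=0$ preserves the subspace $\omega(\mathfrak T)\subset\mathfrak{gl}_r(K)$. It therefore kills the entries of the reduced row echelon basis of this subspace. On $K$, the elements of $\mathfrak D$ are $k$-linear combinations of such $D$. So these entries are constants, and
$$\omega(\mathfrak T)=\mathfrak h\otimes K$$
for a complex subspace $\mathfrak h\subset\mathfrak{gl}_r$. By (2), it is a Lie algebra.

*Step 3: Analytic directions.* Let $K_\mu$ be generated over $E_\mu$ by the image of $\mathcal A$. For large $\mu\supset\lambda$, it is algebraic over $E_\mu(w)$. Extend the analytic derivations $D$ of $E_\mu$ to $K_\mu$ by $Dw=0$. We claim that $\omega(D)\in\mathfrak h\otimes K_\mu$ for large $\mu$.

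Expand $v$ in powers of $w-w^0$ at a sufficiently general complex point $w^0$. The coefficients lie in $\overline E$, and both $\partial_i$ and $D$ act on them termwise. The constant term $v^0$ is a frame satisfying the hypothesis of Lemma 4. So for large $\mu$, the class $\beta$ of $\omega(D)$ modulo $\mathfrak h$ vanishes at $w^0$. By (2),
$$\partial\beta/\partial w_j=-[\omega(\partial/\partial w_j),\beta].$$
The right side is well defined because $\omega(\partial/\partial w_j)$ is $\mathfrak h$-valued. This linear system forces $\beta=0$.

*Step 4: A submersion.* Write $R_\mu=\mathcal W_M/J$, with coordinates $z'=(\mu,t)$. For $\varphi\in\mathcal W_M$, let $\widetilde\varphi\in k[[T_1,\dots,T_M]]$ be its Taylor series at $z'$. Its coefficients are the images in $k$ of the $\partial^\alpha\varphi/\alpha!$.

Localize $\mathcal W_M$ at the preimage of $\mathfrak p_\mu$. By the Jacobian criterion, $\varphi\mapsto\widetilde\varphi$ sends a regular system of parameters of this ring to part of a regular system of parameters. So it is faithfully flat. Hence it suffices to show that $\widetilde g$ vanishes on the formal subscheme $V\subset(k^M,0)$ defined by $\widetilde J$ and $\widetilde f$.

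Let $s'$ be coordinates of a finite projection of $U_\mu$. Taylor expansion along the commuting derivations $\partial/\partial s'_i$ and $\partial/\partial w_j$ gives a homomorphism $\tau:K_\mu\to k[[\sigma]]$. The tangent space at the origin of $\sigma$-space is the space $\mathfrak T_\mu$ of derivations $K_\mu\to k$ which are analytic on $E_\mu$. It contains the restrictions of $k\otimes\mathfrak T$ and of $k\otimes\mathfrak D$.

The form $\omega$ of the frame $\tau(v)$ is $\mathfrak h$-valued by Step 3, and it maps $\mathfrak T_\mu$ onto $\mathfrak h\otimes k$ by Step 2. Its kernel therefore has constant rank, and it is integrable by (2). Let $\Lambda$ be the smooth formal leaf through the origin, and put
$$\Phi=\tau(z')-z':\ \Lambda\to(k^M,0).$$

The ideal $\widetilde J$ vanishes on $\Phi$ by the chain rule. So does $\widetilde\varphi$ for every $\varphi(z)$ representing an element of $\mathfrak p_\lambda$. To see this, use Lemma 3(b): on $\Lambda$ we have $d\tau(a)=\sum\tau(\partial a/\partial s_i)\,d\tau(s_i)$ for all $a\in\mathcal A$. By induction on the order this gives
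$$\tau(a)=\sum_\alpha\frac1{\alpha!}\frac{\partial^\alpha a}{\partial s^\alpha}\,(\tau(s)-s)^\alpha\quad\text{on }\Lambda.$$
Thus $\tau(z)$ factors through the Taylor parametrization of $Z$ by $s$, on which $\widetilde\varphi$ vanishes. In particular, $\Phi$ maps $\Lambda$ into $V$, and $\widetilde g\circ\Phi=0$.

We finally show that $d\Phi$ maps onto the tangent space of $V$. A tangent vector of $V$ consists of an analytic derivation $E_\mu\to k$ and a $t$-component. Extend the derivation to some $D\in\mathfrak T_\mu$. By Steps 2 and 3, there is a $D'\in k\otimes\mathfrak T$ with $\omega(D')=\omega(D)$. Then $D-D'$ is tangent to $\Lambda$.

Subtract the image of $D-D'$ from the given vector. What remains is a combination of the $\partial_i$ and $\partial/\partial t_j$ which kills $f$, so it comes from $k\otimes\mathfrak D$. Since $\omega(\mathfrak D)=0$, it also lies in the image of $d\Phi$.

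As $\Lambda$ is smooth and $d\Phi$ is onto, $\Phi^*$ is injective on the coordinate ring of $V$. So $\widetilde g$ vanishes on $V$, and $g\in(f)R_{\mathfrak p}$. ∎

*Proof of Theorem 2.* We use induction on $n$, the case $n=0$ being trivial. Put $x'=(x_1,\dots,x_{n-1})$, $t=x_n$ and $A=\mathbb C[[x']]$. Split the unknowns as $y=(y',y'')$, where $y''$ collects those of scope $n$. Let $(\widehat y',\widehat y'')$ be a formal nested solution.

By Theorem 3, $R=A\langle t,y''\rangle$ is a regular local ring with completion $\mathbb C[[x,y'']]$. It is Henselian by the implicit function theorem in $\mathcal W$. It is stable under all partial derivatives, hence excellent [Ma, Thm. 102]. By Popescu's theorem [Po], solutions of polynomial equations in the completion of an excellent Henselian local ring can be approximated by solutions in the ring.

The entries of $F(x,\widehat y',y'')$ lie in $R$, and by Taylor's formula
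$$F(x,\widehat y',y'')=\sum\widehat q_i\,\widehat g_i,\qquad\widehat g_i=y''_i-\widehat y''_i,$$
with formal vectors $\widehat q_i$. Approximate $\widehat q_i,\widehat g_i$ by $q_i,g_i$ over $R$ satisfying the same identity. Solve $g=0$ for $y''$ by the implicit function theorem. This gives a solution
$$y''=\varphi(\widehat u(x'),t)$$
of $F(x,\widehat y',y'')=0$, as close to $\widehat y''$ as we wish. Here $\varphi$ has entries in $\mathcal W$, and $\widehat u$ is a vector of formal series in $x'$.

The coefficients of $F(x',t,y',\varphi(u,t))$ with respect to $t$ are definable germs in $(x',y',u)$. Finitely many of them generate the ideal of all. They have the formal nested solution $(\widehat y',\widehat u)$ in the variables $x'$, where $u$ has scope $n-1$. By induction, it can be approximated by a nested solution $(y',u)$ in $\mathcal W$. Then $(y',\varphi(u,t))$ is the required solution. ∎

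## Construction of counterexamples

We now prove (iii) ⇒ (i). Let $g(z)\in\mathcal G$, with $z=(z_1,\dots,z_n)$. Let $G$ be a column of derivatives of $g$ forming a basis of their span over $\mathbb C(z)$. Write $dG=\Omega G$, and let $P$ be a common denominator of $\Omega$.

*Encoding parallel transport.* By induction on $|\alpha|$,
$$\partial^\alpha G/\alpha!=P^{-|\alpha|}B_\alpha G,$$
with polynomial matrices $B_\alpha$ of degree at most $C|\alpha|$, for some integer $C$. With new variables $s$, $y=(y_1,\dots,y_n)$ and $\sigma=(\sigma_1,\dots,\sigma_n)$, put
$$T(s,y,\sigma)=\sum_\alpha s^{C|\alpha|}B_\alpha(y/s)\,\sigma^\alpha.$$
This is a matrix of power series, and Taylor's formula reads
$$G(z+s^CP(z)\sigma)=T(s,sz,\sigma)\,G(z).$$
Take two more variables $\zeta,\eta$. For a scalar series $\pi(\zeta,\eta)$ and a matrix $W(\zeta,\eta,s,y,\sigma)$, consider the condition
$$W\,G(z)\equiv\pi\,G(z+s^CP(z)\sigma)\pmod{y-sz}.\tag{4}$$
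*It is equivalent to $W=\pi T$.* Indeed, after the injective substitution $y=sz$, the coefficient of each monomial in $\zeta,\eta,s,\sigma$ in $W-\pi T$ is polynomial in $z$. The claim follows because the entries of $G$ are linearly independent over $\mathbb C(z)$.

*Restricting to a curve.* Let $\gamma(\zeta)$ be a vector of algebraic Laurent series with $P(\gamma)\ne0$. Choose the parameter so that the pulled-back connection has a formal fundamental matrix $\widehat H\exp(Q+L\log\zeta)$. We must show that $\widehat H$ converges.

Substitute
$$s=\zeta^N,\quad y=\zeta^N\gamma(\zeta),\quad\sigma=\frac{\gamma(\zeta+\zeta\eta)-\gamma(\zeta)}{\zeta^{NC}P(\gamma(\zeta))},\quad\eta=\zeta^{N'}\eta'.\tag{5}$$
For large $N$ and then large $N'$, the right sides are algebraic power series in $\zeta,\eta'$ without constant term. Under (5), the matrix $T$ becomes the parallel transport $T_1$ from $\gamma(\zeta)$ to $\gamma(\zeta+\zeta\eta)$. By uniqueness for differential equations in $\eta$, we have over $\mathbb C((\zeta))[[\eta]]$
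$$T_1=\widehat H(\zeta+\zeta\eta)\,(1+\eta)^L\exp\big(Q(\zeta+\zeta\eta)-Q(\zeta)\big)\,\widehat H(\zeta)^{-1}.\tag{6}$$

*The linear system.* For unknown matrices $\Pi(\zeta)$ and $\Pi'(\zeta,\eta)$, consider the equation
$$\Pi'\,T_1=T_1\,\Pi.\tag{7}$$
For each entry $\pi$ of $\Pi$ and $\Pi'$, introduce an unknown matrix $W=\pi T$ by means of (4). The entries of $\Pi'T-T\Pi$ are sums and differences of entries of these matrices. Equation (7) says that they lie in the ideal of the substitution (5).

Write each ideal membership with unknown multipliers. We obtain a homogeneous linear system with coefficients in $\langle\mathcal G\rangle$ and nested scopes
$$(\zeta)\subset(\zeta,\eta)\subset(\zeta,\eta,s,y,\sigma)\subset(\zeta,\eta,s,y,\sigma,\eta',z).$$

*Its formal solutions.* The matrices $\Pi$ occurring in formal solutions form a $\mathbb C[[\zeta]]$-module $\mathcal M$. A matrix $\Pi=\widehat H\Delta\widehat H^{-1}$ over $\mathbb C((\zeta))$ lies in $\mathcal M[1/\zeta]$ exactly when the coefficients of $T_1\Pi T_1^{-1}$ with respect to $\eta$ have bounded pole order in $\zeta$.

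Split $\Delta$ into blocks according to the distinct entries of $Q$. Conjugation by the exponential in (6) multiplies an off-diagonal block by $\exp(q(\zeta+\zeta\eta)-q(\zeta))$, where $q$ has a pole of some order $m\ge1$. The coefficient of $\eta^j$ in this factor has a pole of order exactly $jm$. The other factors in (6) are invertible over $\mathbb C[[\zeta,\eta]][1/\zeta]$. Hence
$$\mathcal M[1/\zeta]=\{\widehat H\Delta\widehat H^{-1}:\ \Delta\text{ block diagonal}\}.$$

*Conclusion.* By (iii), the convergent elements of $\mathcal M$ are dense in $\mathcal M$, so they generate it. The algebra $\mathcal M[1/\zeta]$ is thus defined over the field of convergent Laurent series, and so is its centre. This field is algebraically closed in $\mathbb C((\zeta))$, so the central idempotents converge.

The minimal central idempotents are the horizontal projectors onto the formal summands belonging to the distinct entries of $Q$. So the connection splits convergently into these summands. After a twist of rank one, each summand is regular singular, and its formal solutions converge. Therefore $\widehat H$ converges. This completes the proof of Theorem 1. ∎

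## Gabrielov's example revisited

In the form given in [ACHK], the example is the equation
$$e=a(x,y)+b(x,y)\,x(\exp z-1)+c(x,y,z)\,(yz-x),\qquad e=\sum_{i\ge1,\ j\ge0}\frac{i!}{(i+j)!}\,x^iz^{j+1}.$$
Its three coefficients are Stokes-free. By Theorem 2, no series from $\mathcal W$ can play the role of $e$. This complements [ACHK], where the decay of $1/k!$ explains why *some* bad convergent series $e$ exists.

The Stokes phenomenon of Gabrielov's $e$ can be seen directly. Comparing coefficients gives
$$x^2\partial_xe+(x-z)e=xz\big((1-x)^{-2}-\exp z\big),$$
$$x\partial_xe+z\partial_ze=(z+1)e+xz(1-x)^{-2}.$$
So $e$ is D-finite, and $(e,\exp z,1)$ solves a connection of rank three. On a line $z=\text{const}\ne0$, this connection has at $x=0$ the formal solution $(u,1,0)$, where
$$u=\sum_{i\ge1}i!\,x^iz^{1-i}$$
is Euler's divergent series.

The coefficient of $x^i$ in $e$ is $i!\,z^{1-i}\big(\exp z-\sum_{k<i}z^k/k!\big)$. Reducing modulo $yz-x$, we find that the formal solution of Gabrielov's equation has
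$$b=\sum_{i\ge1}i!\,y^{i-1}.$$
This is $u/x$ with $x/z$ replaced by $y$. Gabrielov's divergent series is thus a formal solution of the differential equation of $e$ at its irregular singular point.

## Outlook

Theorem 1 settles the question for families of D-finite series. We mention three problems which it leaves open.

First, when the Stokes condition fails, one may ask whether nested solutions can always be approximated by Gevrey or summable ones, as the formula for $b$ suggests. A version of Lemma 4 with summable matrices $H$ would be the natural step.

Second, one would like a similar criterion for solutions of nonlinear algebraic differential equations. Our proof uses the finite dimensional Lie algebra $\mathfrak h$, for which there is no evident substitute in that setting.

Third, the proof relies on Popescu's theorem and gives no estimates. Bounds for the growth of the echelon standard bases of [ACHK] remain to be found, even for algebraic generators.
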